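# The degeneracy loci of a projective Poisson manifold.

Claude

*Autonomous unpublished manuscript*

This note gives a lower bound for the dimension of every degeneracy locus of a holomorphic Poisson structure. Let $M$ be a connected complex projective manifold with Poisson tensor $\pi$, and let $D_{2k}$ be the set where $\pi$ has rank at most $2k$. Bondal [**Bo**] conjectured that $\dim D_{2k}\ge 2k+1$ if $M$ is Fano and $2k<\dim M$, although a count of equations suggests that most of these loci are empty. We prove that
$$\dim D_{2k}\ \ge\ k+1\qquad(0\le 2k<\dim M)$$
for every Poisson structure on a Fano manifold, and more generally whenever $\pi$ pairs to zero with the holomorphic $2$-forms on $M$. Nothing is assumed about the dimension of $M$, the symplectic leaves or the singularities of $\pi$. This is Bondal's estimate up to a factor of two. We do not prove the conjecture itself.

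The difficulty comes from the canonical outer vector field of Brylinski and Zuckerman [**BZ**] and Weinstein [**W**]. Where this field is tangent to the leaves, the canonical bundle is flat along them, and Bott's vanishing theorem [**Bt**] applies. In this way Polishchuk [**P**] and Beauville [**Be**] obtained the conjecture for the largest proper degeneracy locus. On the smaller loci the outer vector field can be transverse to the leaves. The next locus was treated by Gualtieri and Pym [**GP**] in even dimension, and by Druel, Pereira, Pym and Touzet [**DPPT**] in odd dimension. This settles the conjecture up to dimension five. Aza [**A**] shows that, of two distinct consecutive loci, at least one satisfies it.

The closest earlier work is [**DPPT**], which extends an argument of Esteves and Kleiman [**EK**]. It shows that a Poisson subvariety of a Fano manifold has a large singular set, provided that its foliation carries a closed positive current strongly directed by the leaves. Such currents are not known to exist in general. We show that approximately closed currents always exist, of at least half the dimension of the leaves. This is the source of the factor two.

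## 1. Poisson subvarieties and the powers of a Kähler form.

Put $n=\dim M$, $dd^c=\sqrt{-1}\,\partial\bar\partial$ and $\dim\emptyset=-1$. Fix a very ample line bundle $L$ with a Fubini–Study metric. Its curvature $\omega$ is normalized by $dd^c\log|e|^2=-\omega$ for a local holomorphic frame $e$. We assume throughout that
$$\langle\varphi,\pi\rangle=0\quad\text{for every holomorphic 2-form }\varphi\text{ on }M.\tag{H}$$
This holds if $M$ is Fano. Since $\langle\varphi,\pi\rangle$ is constant, it also holds if $\pi$ has a zero.

A *Poisson subvariety* is a closed reduced subvariety preserved by all local hamiltonian flows. Its irreducible components, its singular locus and its intersections with the $D_{2k}$ are again Poisson subvarieties.

Fix an irreducible Poisson subvariety $Y$ on which $\pi$ has generic rank $2r>0$. The *regular set* $U$ consists of the smooth points of $Y$ where the rank is $2r$. The *singular set* is $S=Y\setminus U$. Let $\mathcal F$ be the symplectic foliation of $U$. Its leaves are given their own manifold topology and the metric induced by $\omega$.

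The sheaf of smooth functions is flat over $\mathcal O_M$ [**M**]. Hence the Dolbeault complex $\mathcal S\otimes\mathcal A^{0,\bullet}$ of a coherent sheaf $\mathcal S$ computes its cohomology, and is an exact functor of $\mathcal S$.

Write $\omega=\sqrt{-1}\sum g_{a\bar b}\,dz_a\wedge d\bar z_b$. The operator
$$\iota=\sum g_{a\bar b}\,d\bar z_b\wedge(dz_a\,\lrcorner\ \cdot\,)$$
is an even derivation of $\wedge^\bullet\Theta_M\otimes\mathcal A^{0,\bullet}$, where $\Theta_M$ is the tangent sheaf. Up to a nonzero constant, $\iota^c$ is contraction with $\omega^c$. Thus $\iota\pi$ and the $(0,2)$-form $\beta=\iota^2\pi$ are $\bar\partial$-closed, and $\iota^3\pi=0$. These two classes occur in Hitchin's work [**H**].

**Lemma 1.** *The form $\beta$ is $\bar\partial$-exact.*

Indeed, by Hodge theory $\beta$ is cohomologous to $\bar\varphi$ for a holomorphic $2$-form $\varphi$. Pointwise, $\beta\wedge\varphi\wedge\omega^{n-2}$ is a constant multiple of $\langle\varphi,\pi\rangle\,\omega^n=0$. So $\int\bar\varphi\wedge\varphi\wedge\omega^{n-2}=0$, and $\varphi=0$. ∎

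For $c\le 2r$, let $\mathcal K^c$ and $\mathcal E^c$ be the kernel and the image of
$$\Omega^c_M\longrightarrow\wedge^{2r-c}\Theta_M|_Y,\qquad \xi\mapsto\xi\,\lrcorner\,\pi^r .$$
Then $\mathcal K^c$ consists of the forms which vanish on the leaves of $\mathcal F$, and $\mathcal E^c=\Omega^c_M/\mathcal K^c$.

**Proposition 1.** *Suppose that $r<c\le2r$ and $\dim S\le c-2$. Then the class of $\omega^c$ in $H^c(M,\mathcal E^c)$ is zero.*

To see this, let $\mathcal W\subset\wedge^{2r-c}\Theta_M|_Y$ be the coherent subsheaf of sections which lie in $\wedge^{2r-c}\mathcal F$ over $U$. It contains $\mathcal E^c$, and $\mathcal W/\mathcal E^c$ is supported on $S$. Therefore $H^{c-1}(\mathcal W/\mathcal E^c)=0$, and $H^c(\mathcal E^c)\to H^c(\mathcal W)$ is injective.

By the Leibniz rule, $\iota^c(\pi^r)$ is a linear combination of the products
$$\beta^{\,b}\wedge(\iota\pi)^a\wedge\pi^{r-a-b},\qquad a+2b=c,\quad a+b\le r .$$
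Here $b\ge c-r\ge1$. Since $\iota\pi$ is a combination of hamiltonian vector fields, $(\iota\pi)^a\wedge\pi^{r-a-b}$ is a Dolbeault cocycle with values in $\mathcal W$. By Lemma 1, every product is exact in the Dolbeault complex of $\mathcal W$. ∎

For a $(j,0)$-form $\nu$ put $P(\nu)=(\sqrt{-1})^{j^2}\nu\wedge\bar\nu$. For a positive current $R$ of bidimension $(a,a)$ on a leaf, $|R|$ denotes the measure $R\wedge\omega^a$. It dominates the coefficients of $R$, up to a constant. For other currents of order zero, $|\cdot|$ denotes the total variation.

Let $\varepsilon>0$. An *$\varepsilon$-form of degree $j$* on a leaf $F$ is a nonzero $(j,j)$-form $T$ with $\int_F|T|<\infty$ which is locally of the shape
$$T=|g|^{2/N}e^{\phi}\,P(\nu).$$
Here $N$ is a positive integer, $g$ is a holomorphic function, $\nu$ is a holomorphic $j$-form, and $\phi$ is smooth with $dd^c\phi\ge-\varepsilon\omega$. Since $F$ is connected, the zero set of $T$ is nowhere dense.

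**Proposition 2.** *Suppose that $0\le j<r$, and that some leaf $F$ carries an $\varepsilon$-form of degree $j$ for every $\varepsilon>0$. Then $\dim S\ge 2r-1-j$.*

Put $c=2r-j\ge2$, and suppose that $\dim S\le c-2$. We reach a contradiction in four steps. The second is the computation behind Demailly's integrability theorem [**D2**].

*(a) Moving the Kähler class away from $S$.* Choose nonzero sections $s_1,\dots,s_{c-1}$ of $L$ with no common zero on $S$. Put $M_0=\bigcup\{s_a\ne0\}$ and $\psi_0=\log\sum|s_a|^2$. On $M_0$ the form $\omega+dd^c\psi_0$ is semipositive, and its $(c-1)$-st power is zero.

Call $\theta=\omega+dd^c\psi$ *adapted* if $\psi$ is smooth on $M$, $\theta\ge0$, and $\psi=\psi_0$ near $S$. A product of $c-1$ adapted forms vanishes near $S$.

For any compact $K\subset M\setminus S$, some adapted form is positive definite on $K$. To construct it, take sections $t_a$ of some $L^m$ with common zero set $S$, and put $v=\frac1{2m}\log\sum|t_a|^2$. Then $dd^cv\ge-\omega/2$. Let $\psi$ be a regularized maximum of $\psi_0$ and $v+C$, with $C$ large.

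Fix an adapted form $\theta_1=\omega+dd^c\psi_1$. We claim that there is a smooth $(c,c-1)$-form $\gamma$ on $M$, vanishing near $S$, such that
$$\theta_1^c=\bar\partial\gamma\quad\text{on the leaves of }\mathcal F.\tag1$$
We work in the Dolbeault complex of $\mathcal E^c$. There $\omega^c=\bar\partial\gamma_0$ by Proposition 1. The form
$$\tau(\psi)=\sqrt{-1}\,\partial\psi\wedge\sum_{a=0}^{c-1}\omega^a\wedge(\omega+dd^c\psi)^{c-1-a}$$
satisfies $\bar\partial\tau(\psi)=\omega^c-(\omega+dd^c\psi)^c$. So $\gamma_0-\tau(\psi_0)$ is closed on $M_0$. As $M_0$ is a union of $c-1$ Stein open sets, $H^{c-1}(M_0,\mathcal E^c)=0$. Hence $\gamma_0-\tau(\psi_0)=\bar\partial\xi$.

Let $\chi$ have compact support in $M_0$ and equal $1$ near $S$. Then $\gamma_0-\tau(\psi_1)-\bar\partial(\chi\xi)$ vanishes near $S$ and has differential $\theta_1^c$. A lift to a smooth form vanishing near $S$ gives (1).

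*(b) A local inequality.* Let $T$ be an $\varepsilon$-form on $F$, and put $R=dd^cT+\varepsilon\,\omega\wedge T$. Suppose first that $g=1$, and put $\nu'=\partial\nu+\partial\phi\wedge\nu$. Then $\bar\partial T$ is a constant multiple of $e^\phi\,\nu\wedge\overline{\nu'}$, and
$$R=e^\phi P(\nu')+(dd^c\phi+\varepsilon\omega)\wedge T .$$
Both terms are positive. Hence $R\ge0$, and
$$|\bar\partial T|\le C\big(\varepsilon^{1/2}|T|+\varepsilon^{-1/2}|R|\big),\tag2$$
where $C$ depends only on $r$.

In general we apply this locally to the smooth weight $\phi+\frac1N\log(|g|^2+\delta)$ and let $\delta\to0$. The forms converge locally uniformly to $T$. So $R$ is a positive current, $\bar\partial T$ has order zero, and (2) holds as an inequality of measures.

*(c) Integration by parts.* Take a locally finite foliated atlas of $U$, and a subordinate partition of unity with compact supports. Restricting each function to each plaque of its chart gives a partition of unity on $F$. Its finite partial sums $\chi_\ell$ have compact support in $F$, increase to $1$, and are eventually equal to $1$ near any given point. For compact $K\subset M\setminus S$, their first and second derivatives are bounded on $F\cap K$, uniformly in $\ell$.

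Let $\Xi$ be a smooth $(c-1,c-1)$-form on $M$ which vanishes near $S$. Testing $R$ against $\chi_\ell\Xi$ gives in the limit
$$\int_FR\wedge\Xi=\int_FT\wedge dd^c\Xi+\varepsilon\int_FT\wedge\omega\wedge\Xi .\tag3$$
The right side converges because $T$ has finite mass. If $\Xi$ is a product of adapted forms, the left side converges monotonically. This case shows that $R$ has finite mass on every $F\cap K$, and dominated convergence then gives (3) for all $\Xi$. Testing $\bar\partial T$ against $\chi_\ell\gamma$ and using (1), we get likewise
$$\int_FT\wedge\theta_1^c\le C\int_{F\cap\,\mathrm{supp}\,\gamma}|\bar\partial T| .\tag4$$

*(d) Comparison of masses.* Choose an adapted form $\theta_2=\omega+dd^c\psi_2$ which is positive definite on $\mathrm{supp}\,\gamma$ and at some point of $F$. The constants below do not depend on $\varepsilon$ or $T$. For $0\le a\le c-1$ put
$$\Xi_a=\theta_1^a\wedge\theta_2^{c-1-a},\qquad I_a=\int_FT\wedge\omega\wedge\Xi_a .$$
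Then $I_0>0$, and (3) gives $\int_FR\wedge\Xi_a=\varepsilon I_a$. Applying (3) to $\psi_i\Xi_a$, for $i=1,2$, we find
$$\Big|\int_FT\wedge\theta_i\wedge\Xi_a-I_a\Big|=\Big|\int_F\psi_i\,(R-\varepsilon\,\omega\wedge T)\wedge\Xi_a\Big|\le2\varepsilon\,\|\psi_i\|_\infty\,I_a .$$
Since $\theta_1\wedge\Xi_a=\theta_2\wedge\Xi_{a+1}$, it follows that $I_{a+1}=(1+O(\varepsilon))I_a$. Hence
$$\int_FT\wedge\theta_1^c=(1+O(\varepsilon))\,I_0 .$$
On $F\cap\mathrm{supp}\,\gamma$, the mass of $T$ is at most $CI_0$, and that of $R$ is at most $C\varepsilon I_0$. By (2) and (4), $\int_FT\wedge\theta_1^c\le C\varepsilon^{1/2}I_0$. This is a contradiction for small $\varepsilon$. ∎

## 2. Transcendental leaves and integrable pluricanonical forms.

No Poisson structure appears in this section. Let $B$ be a projective manifold, and let $A$ be a very ample line bundle on $B$, with a metric of curvature $\omega_B>0$. Let $\mathcal H\subset\Theta_B$ be a foliation, that is, a saturated involutive subsheaf, of rank $h\ge1$. Its singular set has codimension at least two. Leaves are taken in the complement of this set.

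We assume that $\mathcal H$ is *purely transcendental*. This means that the algebraic subvarieties of positive dimension which meet the regular set and are tangent to $\mathcal H$ lie in a countable union $\Sigma$ of proper subvarieties.

Campana and Păun proved that a foliation whose canonical bundle is not pseudo-effective is tangent to a rational curve through a general point ([**CP**]; see also [**LPT**, Theorem 2.3]). So $K_{\mathcal H}$ is pseudo-effective, and $K_{\mathcal H}^{\ell}\otimes A$ is big for every $\ell\ge1$. For each $\ell$, choose a nonzero section of a positive power of this bundle, and add its divisor to $\Sigma$.

Fix a leaf $\Lambda\not\subset\Sigma$. We first show that an isolated pole can be created on $\Lambda$ with arbitrarily little curvature. The proof combines the count of sections against jets, familiar from algebraicity criteria such as [**Bs**], with the method of Angehrn and Siu [**AS**] for cutting down a singular locus.

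**Lemma 2.** *For every $\eta>0$ there are a point $b\in\Lambda\setminus\Sigma$ and a quasi-plurisubharmonic function $\psi\le0$ on $\Lambda$ with $dd^c\psi\ge-\eta\,\omega_B$, such that $e^{-\psi}$ is not integrable near $b$ but is locally integrable on a punctured neighborhood of $b$.*

Fix a large integer $\lambda$. We use the following remark.

$(*)$ *Let $W\subset\Lambda$ be a connected locally closed submanifold of dimension $w>0$, and let $b\in W\setminus\Sigma$. For all large $m$ there is $t\in H^0(B,A^m)$ such that $t|_W$ is nonzero and vanishes to order at least $\lambda m$ at $b$.*

Indeed, the Zariski closure $\overline W$ has dimension greater than $w$. Otherwise it would be tangent to $\mathcal H$, hence contained in $\Sigma$. So the restrictions to $W$ of the sections of $A^m$ form a space of dimension at least $\mathrm{const}\cdot m^{w+1}$, while the vanishing imposes $O(m^w)$ conditions.

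Consider the functions on $\Lambda$, not identically $-\infty$, which are finite sums
$$\psi=\sum_\alpha a_\alpha\log\sum_i|t_{\alpha i}|^2,\qquad a_\alpha>0,\quad t_{\alpha i}\in H^0(B,A^{m_\alpha}).$$
Call $\sum a_\alpha m_\alpha$ the *cost* of $\psi$. Such a function is bounded above and satisfies $dd^c\psi\ge-\mathrm{cost}(\psi)\,\omega_B$.

We construct triples $(\psi,b,Z)$ with the following properties: $b\in\Lambda\setminus\Sigma$; the function $e^{-\psi}$ is not integrable near $b$; and $Z\subset B$ is a closed algebraic set containing the non-integrability locus of $e^{-\psi}$ in a neighborhood of $b$ in $\Lambda$. To start, apply $(*)$ to a plaque, and take $\psi=\frac h{\lambda m}\log|t|^2$ and $Z=B$. The cost is $h/\lambda$.

Given a triple, choose a log resolution $\rho$ of the ideals $(t_{\alpha i})_i$ over a neighborhood of $b$ in $\Lambda$. The pull-back of $e^{-\psi}$ times a volume form is locally comparable to $\prod|x_E|^{2(k_E-v_E)}$ times a volume form. Here $E=\{x_E=0\}$ runs over the components of a normal crossing divisor, $k_E$ is the order of the Jacobian along $E$, and $v_E$ is the order of $\psi$.

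Multiply $\psi$ by a constant in $(0,1]$ so that $v_E\le k_E+1$ whenever $b\in\rho(E)$, with equality for some such $E$. On a small neighborhood $\Omega$ of $b$, the function $e^{-(1-\delta)\psi}$ is then locally integrable for every $\delta\in(0,1)$. The non-integrability locus of $e^{-\psi}$ in $\Omega$ is the union of the $\rho(E)$ for which equality holds, and it lies in $Z$. If all these $E$ are contracted to $b$, we stop.

Otherwise, take one of them on which $\rho$ has generic rank $w>0$. Choose $p\in E\cap\rho^{-1}(\Omega)$ such that the rank at $p$ is $w$, no other component passes through $p$, and $b'=\rho(p)\notin\Sigma$. This is possible by Baire's theorem, since $E$ is irreducible and $\rho(E)$ contains $b\notin\Sigma$. A small neighborhood of $p$ in $E$ maps onto a submanifold $W\subset Z$ of dimension $w$.

Take $t$ from $(*)$ for $(W,b')$, with $m$ so large that $\overline W$ is the common zero set of sections $t_i$ of $A^m$. Put
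$$\psi'=(1-\delta)\psi+\frac{h+1}{\lambda m}\log\Big(|t|^2+\sum|t_i|^2\Big),\qquad Z'=\overline W\cap\{t=0\},$$
where $0<\delta v_E<1/\lambda m$. Near $b'$, the non-integrability locus of $e^{-\psi'}$ lies in $Z'$. Moreover $\dim Z'<\dim Z$.

We check that $e^{-\psi'}$ is not integrable near $b'$. Choose coordinates $(y,z)$ on $\Lambda$, centered at $b'$, with $W=\{z=0\}$. Then $x=x_E$ and the $w$ functions $\rho^*y$ are part of a coordinate system at $p$, and $\rho^*z=O(|x|)$. So near $p$,
$$|t|^2+\sum|t_i|^2\le C\big(|x|^2+|y|^{2\lambda m}\big).$$
Restrict the integral to the region $|y|^{\lambda m}\le|x|$, and integrate in all variables except $x$. The result is at least a positive constant times $|x|^{e}$, where
$$e=-2+2\delta v_E-\frac{2(h+1)}{\lambda m}+\frac{2w}{\lambda m}\le-2 .$$
Hence the integral diverges, and $(\psi',b',Z')$ is a new triple. Its cost exceeds the previous one by at most $(h+1)/\lambda$.

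The process stops after at most $\dim B$ steps. Taking $\lambda$ large and subtracting a constant from $\psi$ proves the lemma. ∎

For $s\in H^0(\Lambda,K_\Lambda^N\otimes A^m)$, the metric of $A$ makes $\mu(s)=|s|^{2/N}$ a measure on $\Lambda$.

**Theorem 1.** *For every $\varepsilon>0$ there are integers $N,m\ge1$ with $m/N\le\varepsilon$, and a nonzero section $s\in H^0(\Lambda,K_\Lambda^N\otimes A^m)$, such that $\int_\Lambda\mu(s)<\infty$.*

We use two results of Demailly [**D1**, Théorèmes 1.5 and 5.1].

- The complement of an analytic subset in a projective manifold has a complete Kähler metric.
- Let $(\Lambda,\omega_B)$ be a Kähler manifold of dimension $h$ which admits some complete Kähler metric. Let $G$ be a line bundle with a singular metric of curvature at least $\eta\,\omega_B$, where $\eta>0$. Then every $\bar\partial$-closed $L^2$ form $v$ of type $(h,1)$ with values in $G$ equals $\bar\partial u$, with $\|u\|^2\le\eta^{-1}\|v\|^2$.

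The leaves of a regular foliation on a complete manifold are complete, so the second result applies to our leaf. The iteration below adapts that of Berndtsson and Păun [**BP**].

Fix an integer $\ell\ge\max(2,1/\varepsilon)$. Take $b$ and $\psi$ from Lemma 2, with $\eta=1/2\ell$. By the choice of $\Sigma$, there are $m$ and $N=\ell m$, and a section $s_0$ of $K_\Lambda^N\otimes A^m$ with $s_0(b)\ne0$. Choose a relatively compact coordinate ball $\Omega$ around $b$ such that $e^{-\psi}$ is locally integrable on $\Omega\setminus\{b\}$. Let $\chi$ be a cut-off function supported in $\Omega$ and equal to $1$ near $b$.

Suppose that a section $s_k$ has been constructed, with $s_k(b)=s_0(b)$. Write $\mu_k=\mu(s_k)$. Give $G=K_\Lambda^{N-1}\otimes A^m$ the singular metric for which a section $s$ of $K_\Lambda\otimes G$ has square density
$$e^{-\psi}\,\mu(s)^N/\mu_k^{N-1}.$$
Its local weight is $\psi+\frac{N-1}N\log|g_k|^2+\frac mN\varphi_A$, where $g_k$ represents $s_k$ and $\varphi_A$ is the weight of $A$. So its curvature is at least $\omega_B/2\ell$. We can therefore solve $\bar\partial u=\bar\partial(\chi s_k)$ with
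$$\|u\|^2\le2\ell\int|\bar\partial\chi|^2e^{-\psi}\mu_k\le C\mu_k(\Omega).$$
The last inequality uses the submean property of $|g_k|^{2/N}$, so $C$ is independent of $k$.

Near $b$ the section $u$ is holomorphic and $e^{-\psi}$ is not integrable, so $u(b)=0$. Thus $s_{k+1}=\chi s_k-u$ is holomorphic and $s_{k+1}(b)=s_0(b)$. Since $\psi\le0$,
$$\int_\Lambda\mu_{k+1}^N/\mu_k^{N-1}\le C_0\,\mu_k(\Omega),$$
with $C_0$ independent of $k$. For any relatively compact open set $\Omega'\supset\Omega$ in $\Lambda$, Hölder's inequality gives
$$\mu_{k+1}(\Omega')\le\big(C_0\,\mu_k(\Omega)\big)^{1/N}\mu_k(\Omega')^{1-1/N}.$$

Suppose that $\mu_k(\Omega')>2C_0\,\mu_k(\Omega)$ for all $k$. Then $\mu_{k+1}(\Omega')\le2^{-1/N}\mu_k(\Omega')$, so $\mu_k(\Omega')\to0$. This contradicts the submean inequality, because $s_k(b)=s_0(b)\ne0$.

Hence, for every $\Omega'$, a multiple of some $s_k$ has mass $1$ on $\Omega$ and mass at most $2C_0$ on $\Omega'$. Let $\Omega'$ exhaust $\Lambda$. By the submean inequality and Montel's theorem, a subsequence of these sections converges locally uniformly. The limit has mass $1$ on $\Omega$ and mass at most $2C_0$ on $\Lambda$. ∎

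## 3. The dimension of the singular set.

We return to the Poisson subvariety $Y$. Every foliation on a projective variety is the pull-back of a purely transcendental one under a dominant rational map. This follows from [**LPT**, Lemma 2.4], by taking a target of minimal dimension. Write
$$\mathcal F=f^{-1}\mathcal H,\qquad f:Y\dashrightarrow B,$$
where $B$ is a projective manifold and $\mathcal H$ is purely transcendental of rank $h\ge0$. The general fibers of $f$ have dimension $2r-h$.

Let $\Gamma\subset M\times B$ be the closure of the graph of $f$, with projections $p_1$ and $p_2$. After resolving the rational map from $B$ to the Hilbert scheme of $M$, we may assume that $\Gamma\to B$ is flat.

At a general point $y\in U$, let $V_y=\ker df_y\subset\mathcal F_y$, and let $V_y^\perp$ be its symplectic orthogonal. We put
$$j=j(Y)=\dim\,(V_y\cap V_y^\perp).$$
Then $j\le\min(2r-h,\,h)\le r$. In particular $j=0$ if the leaves are algebraic, and also if $\mathcal F$ is itself purely transcendental.

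**Proposition 3.** *Some leaf of $\mathcal F$ carries an $\varepsilon$-form of degree $j(Y)$ for every $\varepsilon>0$.*

If $h=0$, a general leaf is algebraic and has finite volume, so we can take $T=1$. Assume $h\ge1$.

Let $\Delta\subset U$ be the set where $f$ is undefined or takes its value in the singular set of $\mathcal H$. By flatness, $\Delta$ has codimension at least two. On $U\setminus\Delta$ consider the composite
$$f^*K_{\mathcal H}\longrightarrow\wedge^h\mathcal F^*\longrightarrow\wedge^j\mathcal F^*,\tag5$$
where the first map is pull-back and the second is contraction with $\pi^{(h-j)/2}$. The composite is nonzero, since $\pi$ has rank $h-j$ on the annihilator of $V_y$ in $\mathcal F_y^*$. The line bundle $f^*K_{\mathcal H}$ extends to a line bundle $\mathcal N$ on $U$, and (5) extends to $U$ by Hartogs' theorem. For some $d\ge1$ there is also a nonzero map
$$p_2^*A\longrightarrow p_1^*L^d\tag6$$
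on $\Gamma$. Its norm is bounded, because $\Gamma$ is compact.

Almost every leaf meets $\Delta$ in codimension at least two. Indeed, Sard's theorem, applied to the smooth strata of $\Delta$, shows this for almost every plaque of a foliated chart. The leaves through a null set of plaques form a null set, since the holonomy pseudogroup is countably generated.

We can therefore choose $y\in U\setminus\Delta$ with the following properties: $f$ is a submersion at $y$; $f(y)\notin\Sigma$; the maps (5) and (6) are nonzero at $y$; and the leaf $F$ through $y$ meets $\Delta$ in codimension at least two. Then $F\setminus\Delta$ is connected, so $f$ maps it into the leaf $\Lambda$ of $\mathcal H$ through $f(y)$. This map is a submersion at $y$.

Take $s$ on $\Lambda$ from Theorem 1, with $m/N\le\varepsilon/d$. By means of (6), $f^*s$ gives a nonzero section of $\mathcal N^N\otimes L^{dm}$ on $F\setminus\Delta$. It extends to $F$ by Hartogs' theorem. Write it locally as $g\,\sigma^N\otimes e^{dm}$, where $\sigma$ and $e$ are frames of $\mathcal N$ and $L$. Let $\nu$ be the image of $\sigma$ under (5). Then
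$$T=|g|^{2/N}\,|e|^{2dm/N}\,P(\nu)$$
is a well-defined nonzero form on $F$, and $dd^c\log|e|^{2dm/N}\ge-\varepsilon\omega$.

It remains to bound its mass. Since $\pi$ and (6) are bounded,
$$|T|\le C\,f^*\mu(s)\wedge\omega^{2r-h}\quad\text{on }F\setminus\Delta .$$
The fibers of $F\setminus\Delta\to\Lambda$ inject into the fibers of $\Gamma\to B$, which have dimension $2r-h$ and constant degree. By Fubini's theorem, $\int_F|T|\le C'\int_\Lambda\mu(s)<\infty$. ∎

Proposition 2 does not apply when $j=r$, that is, when the fibers of $f$ are lagrangian. For this case we use Bott's argument on $B$.

**Proposition 4.** *If $1\le h\le r$, then $\dim S\ge2r-h$.*

Put $a=2r-h$, and suppose that $\dim S\le a-1$. Since $r<a+1\le2r$, Proposition 1 gives
$$\omega^{a+1}=\bar\partial\gamma+\kappa,$$
where $\gamma$ is a smooth form and $\kappa$ is a Dolbeault cocycle with values in $\mathcal K^{a+1}$.

Let $I(\xi)=p_{2*}(\xi\wedge[\Gamma])$ be integration along the fibers of $\Gamma\to B$, with values in currents on $B$. It lowers the bidegree by $(a,a)$ and commutes with $\bar\partial$.

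Up to a positive factor, the class of $\zeta=I(\omega^{a+1})$ is that of the divisor of points $b$ whose fiber $\Gamma_b$ meets a general linear space of codimension $a+1$. This is the pull-back of the hyperplane class under the morphism which sends $b$ to the Chow form of $\Gamma_b$. That morphism is generically injective. Hence
$$[\zeta]^{\dim B}\ne0.\tag7$$

Cover $B$ by Stein open sets $B_i$, and put $\mathcal K'=p_1^*\mathcal K^{a+1}\otimes\mathcal O_\Gamma$. All fibers of $\Gamma\to B$ have dimension $a$, so $H^{a+1}(M\times B_i,\mathcal K')=0$. Thus $\kappa=\bar\partial\kappa_i$ over $B_i$ in the Dolbeault complex of $\mathcal K'$. The operator $I$ is defined on this complex, through the natural map $\mathcal K'\to\Omega^{a+1}_{M\times B}\otimes\mathcal O_\Gamma$.

The $(1,0)$-currents $\eta_i=I(\kappa_i)$ satisfy $\bar\partial\eta_i=\zeta-\bar\partial I(\gamma)$. Their differences are therefore holomorphic $1$-forms. They form a Čech cocycle which represents $\pm[\zeta]$ in $H^1(B,\Omega^1_B)$.

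Over a dense Zariski open subset of $B$, the current $\eta_i$ is a smooth form, computed by integration along the fibers of a resolution of $\Gamma$. It annihilates $\mathcal H$ there, because $\kappa_i$ vanishes on the leaves of $f^{-1}\mathcal H$. So the cocycle takes its values in the conormal sheaf of $\mathcal H$. This sheaf has rank $\dim B-h<\dim B$, so the cup power of order $\dim B$ of the cocycle is zero. This contradicts (7). ∎

If $j<r$, Propositions 2 and 3 give $\dim S\ge2r-1-j\ge r$. If $j=r$, then $h=r$, and Proposition 4 gives $\dim S\ge r$. We have proved

**Theorem 2.** *Let $(M,\pi)$ be a projective Poisson manifold satisfying* (H). *Let $Y$ be an irreducible Poisson subvariety of generic rank $2r>0$, with singular set $S$. Then*
$$\dim S\ \ge\ \max\big(r,\ 2r-1-j(Y)\big).$$

Now let $Y_0$ be a Poisson subvariety not contained in $D_{2k}$. Among the irreducible Poisson subvarieties of $Y_0$ which are not contained in $D_{2k}$, choose one of minimal dimension, and call it $Y$. Its generic rank $2r$ is at least $2k+2$. The components of its singular set $S$ are Poisson subvarieties of smaller dimension, so $S\subset Y_0\cap D_{2k}$. Theorem 2 now yields our main result.

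**Theorem 3.** *Let $(M,\pi)$ be a connected projective Poisson manifold such that $\pi$ pairs to zero with every holomorphic $2$-form. If $k\ge0$ and $Y_0$ is a Poisson subvariety not contained in $D_{2k}$, then*
$$\dim\,(Y_0\cap D_{2k})\ \ge\ k+1 .$$
*In particular, $\dim D_{2k}\ge k+1$ whenever $0\le2k<\dim M$. If $j(Y)=0$ for every irreducible Poisson subvariety $Y$ of positive rank, both bounds improve to $2k+1$.*

For the second assertion, take $Y_0=M$. If $M=D_{2k}$, there is nothing to prove.

**Corollary.** *Every Poisson structure on a Fano manifold $M$ satisfies $\dim D_{2k}\ge k+1$ for $0\le2k<\dim M$. Bondal's conjecture holds if $\dim M\le7$.*

Indeed, the two bounds agree for $k=0$. In dimension at most seven, the cases $k\ge1$ are covered by [**P**], [**GP**] and [**DPPT**].

A simple example shows that $j=r$ does occur. Let $v$ be a homogeneous quadratic vector field in the variables $x_1,x_2,x_3$, whose foliation of $\mathbb P^2$ has no rational first integral. The bivector $\partial/\partial x_0\wedge v$ defines a Poisson structure on $\mathbb P^3$. Its general leaves are cones over the leaves of $v$, and $f$ is the projection from their common vertex. So $h=j=r=1$. The tensor vanishes on the lines which join the vertex to the singular points of the plane foliation, in agreement with Proposition 4.

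When $Y_0=M$, the subvariety $Y$ used for Theorem 3 may be chosen minimal among those preserved by all local Poisson vector fields. If $M$ is Fano and the canonical outer vector field is tangent to the leaves of this $Y$, then $\dim S\ge2r-1$ by [**GP**, Lemma 16], whatever the value of $j(Y)$. What remains of Bondal's conjecture therefore concerns subvarieties with $j(Y)>0$ on which the outer vector field is transverse to the general leaf. We expect that $\dim S\ge2r-1$ for these as well.
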